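\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\g{{\mathfrak g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Maximal functions]{Dimension free boundedness of\\ maximal functions on homogeneous groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy--Littlewood maximal function, spherical means, homogeneous groups, transference method.}
\subjclass{42B25, 43A80, 22E30.}

\begin{abstract}
We extend Stein's dimension free maximal theorem to all homogeneous Lie groups. For the Hebisch--Sikora distances, the $L^p$ norm of the centred Hardy--Littlewood maximal operator, $1<p<\infty$, is bounded in terms of $p$ and the largest dilation weight alone. For the Carnot--Carath\'eodory distance this fails for every finite $p$, already in step two. We also show that Stein's spherical maximal theorem does not extend to step three, where there are groups of arbitrarily large rank with critical exponent exactly $3/2$.
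\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a real Lie algebra of dimension $N$, with an inner product and a symmetric derivation $D$ whose eigenvalues lie in $[1,s]$. Then $\g$ is nilpotent of step at most $s$. We identify the simply connected group $G$ with $\g$ by the exponential map, so that Haar measure is Lebesgue measure and the dilations $\delta_t=t^D$ are automorphisms. Every homogeneous group arises in this way. For a stratified group with layers $V_1,\dots,V_s$ we take $D=j$ on $V_j$. Given a bounded set $B\subset G$ of positive measure, we consider
$$M_Bf(x)=\sup_{t>0}\frac1{|B|}\int_B|f(x\cdot\delta_ty)|\,dy.$$
Hebisch and Sikora \cite{HS} showed that every sufficiently small Euclidean ball $B$ centred at $0$ is the unit ball of a left invariant homogeneous distance. Then $M_B$ is the centred Hardy--Littlewood maximal operator of that distance. Multiplying the inner product by a large constant, we can always arrange that
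\begin{equation}\label{norm}
|[x,y]|\le|x||y|,\qquad x,y\in\g .
\end{equation}
Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{norm}, and let $B$ be a Euclidean ball centred at $0$ of radius at most $1$. For $1<p<\infty$,
$$\|M_Bf\|_p\le C_{p,s}\|f\|_p,$$
where $C_{p,s}$ depends neither on the dimension nor on the group law.
\end{thm}

For $\R^N$ with the usual dilations this is Stein's theorem \cite{SS}; see \cite{DGM} for its history, and \cite{WN} for mixed homogeneities on $\R^N$. Zienkiewicz \cite{Z} obtained dimension free bounds on the Heisenberg groups, and vector valued versions are given in \cite{GG}. Weak type bounds growing linearly with the dimension are known on groups of Heisenberg type \cite{LQ}. For general homogeneous groups, the best estimate known to us is $C_p(Q\log Q)^{1/p}$, where $Q=\operatorname{tr}D$. It follows from the weak type theorem of Naor and Tao \cite{NaT}.

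Our proof starts from the idea used by Sanjay and Thangavelu \cite{ST} for the Riesz transforms of the Grushin operator, which goes back to \cite{P,CMZ,LP}. One writes the operator as an average of measure preserving translations and lets the derivative fall on the kernel. The whole gradient is then controlled by the moments of a single linear form, and these do not depend on the dimension. We iterate this device, with a Gaussian on $\g$ in place of the heat kernel, to control derivatives of every order in the dilation parameter.

The choice of the ball matters. In step two, the combination of rotations and transference used in \cite{ST} handles all biradial balls, without \eqref{norm}. On the other hand, the most natural distance admits no dimension free bound.

\begin{thm}\label{two}
Let $1<p<\infty$.
\begin{itemize}
\item[(i)] Let $G$ be stratified of step two, with any inner products on its layers. Let
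$$B=\{(x,z)\in V_1\times V_2:|x|\le r_0,\ |z|\le h(|x|)\}$$
be a compact neighbourhood of $0$ with $\delta_tB\subset B$ for $t\le1$. Then $\|M_B\|_{p\to p}\le C_p$.
\item[(ii)] Let $G$ be the step two group with orthonormal generators $X_0,\dots,X_n$, $n\ge2$, and nonzero brackets $[X_0,X_j]=Y_j$, $1\le j\le n$. Its Carnot--Carath\'eodory unit ball satisfies
$$\|M_B\|_{p\to p}\ge c\,(n/\log n)^{1/(2p)}.$$
\end{itemize}
\end{thm}

Part (i) includes the Kor\'anyi balls of all groups of Heisenberg type. Part (ii) contrasts with the behaviour of the Riesz transforms, which are uniformly bounded on all stratified groups for $1<p\le2$ \cite{MWZ}.

Part (i) rests on the spherical maximal operator of Nevo and Thangavelu \cite{NeT},
$$\mathcal S_Gf(x)=\sup_{t>0}\int_{S^{d-1}}|f(x\cdot t\omega)|\,d\omega ,$$
where $d=\dim V_1$ is the rank and $d\omega$ is normalised measure on the unit sphere of $V_1$. Following work on Heisenberg and M\'etivier groups \cite{NeT,NT,MS}, Ryu and Seeger \cite{RS} proved that on every step two group with $d\ge3$ this operator is bounded in the Euclidean range $p>d/(d-1)$. In higher step we know only of results for lacunary radii \cite{GHW}. We show that the Euclidean range is then false, so Theorem \ref{main} cannot be reached by this route.

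Let $\mathcal E_n$ be the step three group with orthonormal generators $X_0,\dots,X_n$ and nonzero brackets
$$[X_j,X_0]=Y_j,\qquad [X_j,Y_j]=Z,\qquad 1\le j\le n .$$

\begin{thm}\label{three}\leavevmode
\begin{itemize}
\item[(i)] For $n\ge5$, $\mathcal S_{\mathcal E_n}$ is bounded on $L^p$ if and only if $p>3/2$. Its norm is then bounded independently of $n$.
\item[(ii)] On the free nilpotent group of rank $d\ge2$ and step $s\ge4$, $\mathcal S_G$ is unbounded on $L^p$ for $p<2-\frac1{s-2}$.
\item[(iii)] Without \eqref{norm}, Theorem \ref{main} fails on the groups $\mathcal E_n$ for $1<p\le3/2$.
\end{itemize}
\end{thm}

By Proposition \ref{transfer}, all our upper bounds hold with the same constants for measure preserving actions of $G$. We do not know whether the dependence on $s$ in Theorem \ref{main} is necessary.

\section{Maximal functions on homogeneous groups}
We first reduce maximal inequalities to two $L^2$ estimates. Let $\mu$ be a compactly supported probability measure on $G$, invariant under $y\mapsto y^{-1}=-y$. The averages
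$$A_tf(x)=\int f(x\cdot\delta_ty)\,d\mu(y)$$
are self-adjoint contractions, conjugate to one another by dilations. Operator norms without a subscript are taken on $L^2(G)$.

\begin{prop}\label{crit}
Let $k\ge1$ and $0<\beta\le1/2$. Suppose that
\begin{equation}\label{hyp}
\|(t\partial_t)^jA_t\|\le K\quad(1\le j\le k),\qquad \|(I-A_t)A_1\|\le Kt^{2\beta}\quad(t\le1).
\end{equation}
Then $\|\sup_t|A_tf|\|_p\le C\|f\|_p$ for $p>1+\frac1{2k}$, with $C$ depending only on $p,k,\beta,K$.
\end{prop}

The scheme of the proof is due to Bourgain \cite{B} and Carbery \cite{C}, with the bootstrap of \cite{NSW}; see also \cite{MSZ}. We replace the Poisson semigroup by a stable semigroup, in the spirit of \cite{Gl}, built from $\mu$ itself. For every symmetric Markov semigroup $P_u$, the operators $\sup_u|P_uf|$ and $(\int_0^\infty|u\partial_uP_uf|^2\,du/u)^{1/2}$ are bounded on $L^p$, $1<p<\infty$, with constants depending only on $p$ \cite{S,Co}.

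\begin{proof}
We may assume that $f\in C_c(G)$ and, by interpolation with $L^\infty$, that $p<2$.

\emph{One scale.} Decompose the function $u\mapsto A_{2^u}$ into Littlewood--Paley pieces $A^{(j)}_u$, $j\ge0$, in the real variable $u$. Both $A_u^{(j)}$ and $2^{-j}\partial_uA_u^{(j)}$ have norm $O(1)$ on $L^1$ and $O(2^{-jk})$ on $L^2$. Interpolate, and use
\begin{equation}\label{sob}
\sup_{[0,1]}|a|^q\le\int_0^1|a|^q+q\int_0^1|a|^{q-1}|a'| .
\end{equation}
The $L^q$ norm of $f\mapsto\sup_{0\le u\le1}|A^{(j)}_uf|$ is then $O(2^{j/q-2jk(1-1/q)})$. Summing in $j$, we get
\begin{equation}\label{local}
\Big\|\sup_{1\le t\le2}|A_tf|\Big\|_q\le C\|f\|_q,\qquad 1+\tfrac1{2k}<q\le2 .
\end{equation}

\emph{Almost orthogonality.} Let $L$ be the nonnegative operator associated with the Dirichlet form
$$\|L^{1/2}f\|_2^2=\int_0^\infty\langle(I-A_t)f,f\rangle\,t^{-1-\beta}\,dt .$$
This form is finite on $C_c^\infty(G)$ and homogeneous of degree $\beta$, and $P_u=e^{-uL}$ is a symmetric Markov semigroup. By \eqref{hyp} and dilation, $\|L^{1/2}A_t\|\le C$ for $1\le t\le2$. Since $(I-A_t)^2\le2(I-A_t)$, we also have
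$$\int_1^2\|(I-A_t)f\|_2^2\,dt\le C\|L^{1/2}f\|_2^2.$$
Splitting $f$ spectrally at $L=1$, we obtain
$$\int_1^2\|(A_t-P_1)f\|_2^2\,dt\le C\|w(L)f\|_2^2,\qquad w(\lambda)=\min(\lambda,\lambda^{-1})^{1/2}.$$
For $i\in\mathbb Z$ put
$$E_if=\sup_{2^i\le t\le2^{i+1}}|(A_t-P_{2^{i\beta}})f|,\qquad W_i=P_{2^{i\beta}}-P_{2^{(i+1)\beta}}.$$
By \eqref{sob} with $q=2$ and dilation, $\|E_if\|_2^2\le C\|f\|_2\|w(2^{i\beta}L)f\|_2$. The Cauchy--Schwarz inequality and the spectral theorem now give, for some $c=c(\beta)>0$,
\begin{equation}\label{orth}
\sum_i\|E_iW_{i+j}f\|_2^2\le C2^{-c|j|}\|f\|_2^2 .
\end{equation}

\emph{All scales.} Restrict $i$ to a finite set and $t$ to the corresponding intervals. The $L^p$ norm $\mathfrak M$ of the restricted maximal operator is finite by \eqref{local}. Fix $q\in(1+\frac1{2k},p)$.

The map $(f_i)\mapsto(E_if_i)$ has norm at most $C$ on $L^q(\ell^q)$. By positivity it has norm at most $\mathfrak M+C$ on $L^p(\ell^\infty)$. Hence its norm on $L^r(\ell^2)$ is at most $C(\mathfrak M+1)^{1-q/2}$, where $1/r=1/2+(1-q/2)/p$, so that $q<r<p$.

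Apply this to $f_i=W_{i+j}f$, whose $L^r(\ell^2)$ norm is at most $C\|f\|_r$ by the square function inequality. Then interpolate with \eqref{orth} and sum in $j$. The operators $W_i$ sum to the identity on $(\ker L)^\perp$, while each $E_i$ vanishes on $\ker L$. Therefore
$$\mathfrak M\le C+C(\mathfrak M+1)^{1-q/2}.$$
This bounds $\mathfrak M$ independently of the restriction.
\end{proof}

\section{A representation for the derivatives of Gaussian averages}
In this section and in Section \ref{sec:main} we multiply the norm of $\g$ by $\sqrt N$. The unit ball then has radius $\sqrt N$, and \eqref{norm} becomes
\begin{equation}\label{small}
|[x,y]|\le N^{-1/2}|x||y| .
\end{equation}
Constants may depend on $s$ and on orders of differentiation, but never on $N$.

Fix an orthonormal basis $e_i$. We write $X_v$ for the left invariant field of $v\in\g$, acting in the variable $x\in G$. Put $X_i=X_{e_i}$, $\nabla=(X_i)$ and $\Div U=\sum X_iU_i$. Ordinary derivatives in $y\in\g$ are denoted by $\partial=(\partial_i)$. Their adjoints for the standard Gaussian measure $\gamma$ are $\partial_i^*=y_i-\partial_i$, and $\partial^*\cdot U=\sum\partial_i^*U_i$. Tensors carry the Hilbert--Schmidt norm.

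For $\varphi$ smooth and compactly supported in $\Omega=\{|y|<2\sqrt N\}$, and for $\eta\ge1$, set
$$T_t^\varphi f(x)=\int f(x\cdot\delta_ty)\varphi(y)\,d\gamma(y),\qquad
\|\varphi\|_{m,\eta}^2=\sum_{j\le m}\eta^{-2j}\int|\partial^j\varphi|^2\,d\gamma .$$

\begin{prop}\label{gauss}
For each $k$ there is $m=m(k,s)$ such that
$$\|\nabla^kT_1^\varphi\|\le C\eta^k\|\varphi\|_{k,\eta},\qquad
\|(t\partial_t)^kT_t^\varphi\|\le C\|\varphi\|_{m,1}.$$
\end{prop}

Estimating $\partial_t$ by the total variation of the differentiated kernel would cost a factor $\sqrt N$. The following representation avoids this loss.

\begin{lem}\label{rep}
Let $f\in C_c^\infty(G)$ and $F(x,y)=f(x\cdot y)$.
\begin{itemize}
\item[(i)] Up to the order of the indices, $\nabla^kF=(J^T\partial)^kF$. Here $J(y)=\ad_y/(e^{\ad_y}-1)$ is a polynomial in $\ad_y$ of degree less than $s$.
\item[(ii)] There is a noncommutative polynomial $\Pi_k$, depending only on $k$ and $s$, such that
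$$(Dy\cdot\partial)^kF=\Pi_k(Z_0,\dots,Z_k)F,\qquad Z_j=\partial^*\cdot D^j\nabla+\Div D^j\partial .$$
\end{itemize}
\end{lem}

\begin{proof}
Differentiating $f(x\cdot\epsilon e_i\cdot y)$ at $\epsilon=0$ gives $X_iF=\tilde X_iF$, where $\tilde X_i=J(y)e_i\cdot\partial$ is the right invariant field in $y$. Derivatives in $x$ commute with derivatives in $y$. Thus $X_{i_1}\cdots X_{i_k}F=\tilde X_{i_k}\cdots\tilde X_{i_1}F$, which is (i).

Put $\mathcal V=Dy\cdot\partial$. By the case $k=1$ of (i), $\mathcal VF=X_{v(y)}F$, where
$$v(y)=J(y)^{-1}Dy=\sum_{0\le j<s}\frac{\ad_y^jDy}{(j+1)!}.$$
Since $y_i=\partial_i^*+\partial_i$ and $D$ is symmetric, $X_{D^jy}=Z_j$. The map $v\mapsto X_v$ preserves brackets, so $X_{v(y)}$ is a combination of iterated commutators of $Z_0$ and $Z_1$. This proves (ii) for $k=1$. The general case follows by induction from $[\mathcal V,Z_j]=Z_{j+1}$ and
$$\mathcal V\Pi_kF=[\mathcal V,\Pi_k]F+\Pi_k\mathcal VF.\qedhere$$
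\end{proof}

\begin{lem}\label{div}
If the $U_i$ are smooth, compactly supported, Hilbert space valued functions on $G$, then
$$\|\nabla^a\Div U\|_2\le C\sum_{i\le a+1}\|\nabla^iU\|_2 .$$
\end{lem}

\begin{proof}
Let $c_{ijl}=\langle[e_i,e_j],e_l\rangle$. Contract one index with a unit vector. By \eqref{small}, the resulting matrix has operator norm at most $N^{-1/2}$, hence Hilbert--Schmidt norm at most $1$. By duality, contraction with $c$ over any two indices is a map of norm at most $1$ from matrices to vectors.

The $X_i$ are skew-adjoint, so
$$\|\Div U\|_2^2=\sum_{i,j}\langle X_jU_i,X_iU_j\rangle+\sum_{i,j,l}c_{ijl}\langle X_lU_i,U_j\rangle
\le\|\nabla U\|_2^2+\|\nabla U\|_2\|U\|_2 .$$
This is the case $a=0$. The identity $X_j\Div U=\Div(X_jU)+\sum_{i,l}c_{jil}X_lU_i$ gives the other cases by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
We claim that tensor valued test functions $U$ on $\Omega$ satisfy
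\begin{equation}\label{ops}
\|\partial U\|_{m,\eta}+\|\partial^*\cdot U\|_{m,\eta}\le C\eta\|U\|_{m+1,\eta},\qquad
\|JU\|_{m,\eta}\le C\|U\|_{m,\eta}.
\end{equation}
The bound for $\partial$ is clear. The bound for $\partial^*$ follows from $[\partial_i,\partial_j^*]=\delta_{ij}$ and the standard Gaussian identity
$$\int|\partial^*\cdot U|^2\,d\gamma=\int\Big(|U|^2+\sum_{i,j}\langle\partial_iU_j,\partial_jU_i\rangle\Big)d\gamma .$$
For the last bound, note that by \eqref{small} each of the $N^j$ matrices $\partial_{i_1}\cdots\partial_{i_j}J$ has operator norm at most $CN^{-j/2}$ on $\Omega$. Thus $|(\partial^jJ)u|\le C|u|$, and the Leibniz rule applies.

For a function $F(x,y)$, view $F(x,\cdot)$ as a functional on test functions on $\Omega$, by integration against $\gamma$. Take its norm dual to $\|\cdot\|_{m,\eta}$, and then the $L^2(G)$ norm in $x$. Denote the resulting Hilbertian seminorm by $\|F\|_{-m}$. Dualising \eqref{ops}, we get
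$$\|\partial F\|_{-m-1}+\|\partial^*\cdot F\|_{-m-1}\le C\eta\|F\|_{-m},\qquad\|J^TF\|_{-m}\le C\|F\|_{-m}.$$
For $F=f(x\cdot y)$, invariance of Haar measure gives $\|F\|_0\le\|f\|_2$. Lemma \ref{rep}(i) therefore yields
\begin{equation}\label{neg}
\|\nabla^kF\|_{-k}\le C\eta^k\|f\|_2 .
\end{equation}
Pairing with $\varphi$ proves the first assertion.

For the second, take $\eta=1$ and put $[H]_{a,m}=\sum_{i\le a}\|\nabla^iH\|_{-m}$. The dual estimates and Lemma \ref{div} give
$$[Z_jH]_{a,m+1}\le C[H]_{a+1,m}.$$
If $\Pi_k$ has degree $b$, then Lemma \ref{rep}(ii) and \eqref{neg} give
$$\|(Dy\cdot\partial)^kF\|_{-2b}\le C[F]_{b,b}\le C\|f\|_2 .$$
Pairing with $\varphi$ proves the assertion at $t=1$. Dilation gives it for all $t$.
\end{proof}

\section{A transference result}
We use Calder\'on's principle \cite{Ca} in the following form, for lower as well as upper bounds.

\begin{prop}\label{transfer}
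Let $\mu$ be a compactly supported probability measure on a homogeneous group $H$. Suppose that $f\mapsto\sup_t\int|f(x\cdot\delta_ty)|\,d\mu(y)$ has norm $K$ on $L^p(H)$. If $H$ acts on the right on a $\sigma$-finite space $X$ by measure preserving maps, then the same formula defines an operator of norm at most $K$ on $L^p(X)$.
\end{prop}

\begin{proof}
It suffices to treat the supremum $M$ over a finite set of $t$. Let $\Gamma$ be a compact set containing the corresponding supports, and let $B$ be a Euclidean ball centred at $0$. For $x\in X$, apply the hypothesis to the function $h\mapsto f(x\cdot h)$ restricted to $(\delta_RB)\Gamma$. Integration in $x$ gives
$$|\delta_RB|\,\|Mf\|_p^p\le K^p\,|(\delta_RB)\Gamma|\,\|f\|_p^p .$$
The ratio of the two volumes is $|B\cdot\delta_{1/R}\Gamma|/|B|$, which tends to $1$ as $R\to\infty$.
\end{proof}

\begin{prop}\label{rot}
Let $G$ and $H$ be stratified groups of ranks $d\ge k$. Suppose that for every $k$-dimensional subspace $E\subset V_1$, some homomorphism $H\to G$ maps the first layer of $H$ isometrically onto $E$. Then $\|\mathcal S_G\|_{p\to p}\le\|\mathcal S_H\|_{p\to p}$.
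\end{prop}

\begin{proof}
As in \cite{SS}, normalised measure on $S^{d-1}$ is the average over $E$ of the normalised measures on $S^{d-1}\cap E$. For each $E$, let $H$ act on $G$ by right translations through the given homomorphism. Now apply Proposition \ref{transfer} and Minkowski's inequality.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
We return to the normalisation \eqref{small}. Let $\theta$ be uniformly distributed on the sphere of radius $\sqrt N$ in $\g$, and put
$$S_\rho f(x)=\E f(x\cdot\rho\theta),\qquad S[h]=\int h(u)S_{1+u}\,du,\qquad h_\epsilon(u)=\epsilon^{-1}h(u/\epsilon).$$
The Gaussian lives on a shell of relative thickness $N^{-1/2}$, and the ball on one of relative thickness $N^{-1}$. The next lemma shows that the intermediate scales are negligible.

\begin{lem}\label{shell}
Let $h$ be real and range over a bounded subset of $C_c^\infty[-\frac14,\frac14]$. Let $N^{-1}\le\epsilon\le N^{-1/2}$ and $\eta=(\epsilon\sqrt N)^{-1}$.
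\begin{itemize}
\item[(i)] We have $S[h_\epsilon]=T_1^\varphi$, where $\|\varphi\|_{m,\eta}\le C_m\eta$ for every $m$.
\item[(ii)] If $\int u^jh(u)\,du=0$ for $0\le j<\ell$, then $\|S[h_\epsilon]\|\le C_\ell N^{1/4-\ell/8}$.
\end{itemize}
\end{lem}

\begin{proof}
Under $\gamma$, the variable $\rho=|y|/\sqrt N$ has density $\chi(\rho)=c_N\rho^{N-1}e^{-N\rho^2/2}$. We take $\varphi=h_\epsilon(\rho-1)/\chi(\rho)$. By Stirling's formula, $\sqrt N/\chi(1+u/\sqrt N)$ and each of its derivatives are bounded on $|u|\le1/4$, uniformly in $N$. Hence, as a function of $w=(|y|^2-N)/\sqrt N$, the weight $\varphi$ has $j$th derivative $O(\eta^{j+1})$. On $\Omega$ we have $|\partial w|\le4$, $|\partial^2w|=2$ and $\partial^3w=0$. The chain rule now gives (i).

For a tensor $a$ of order $\ell$ we have
$$\E|\langle\theta^{\otimes\ell},a\rangle|^2\le\int|\langle y^{\otimes\ell},a\rangle|^2\,d\gamma\le C_\ell N^{\ell/2}|a|^2 .$$
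The first inequality holds because $\int|y|^{2\ell}d\gamma\ge N^\ell$. The second follows from Wick's formula: a pairing takes at most $\ell/2$ traces in each copy of $a$, and each trace costs $\sqrt N$.

Since $\rho\mapsto\rho\theta$ is a one parameter subgroup, $\partial_\rho^\ell S_\rho g(x)=\E(X_\theta^\ell g)(x\cdot\rho\theta)$. Thus
$$\|\partial_\rho^\ell S_\rho g\|_2\le CN^{\ell/4}\|\nabla^\ell g\|_2.$$
In (ii), $h$ is the $\ell$th derivative of a function supported in $[-\frac14,\frac14]$. Integration by parts therefore gives
$$\|S[h_\epsilon]g\|_2\le C\epsilon^\ell N^{\ell/4}\|\nabla^\ell g\|_2 .$$
Take $g=S[h_\epsilon]f$, and use (i) and Proposition \ref{gauss}. As $S[h_\epsilon]$ is self-adjoint,
$$\|S[h_\epsilon]\|^2=\|S[h_\epsilon]^2\|\le C\epsilon^\ell N^{\ell/4}\eta^{\ell+1}=C\eta N^{-\ell/4}.$$
Since $\eta\le\sqrt N$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
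Fix a nonnegative $\phi\in C_c^\infty(0,\frac18)$ of integral one. Let $\mu$ be the law of $(1+u)\theta$, where $u$ is independent of $\theta$ and has density $\phi_{1/N}$. Write $\mu_\rho$ for the image of $\mu$ under $y\mapsto\rho y$.

The measure $\int_0^1\mu_\rho\,N\rho^{N-1}d\rho$ is a mixture of the uniform measures on balls of radii $(1+u)\sqrt N$, $0\le u\le1/N$. It therefore dominates $e^{-1}$ times the uniform measure on the ball of radius $\sqrt N$. Multiplying $y$ by $\rho\le1$ amounts to multiplying the bracket by $\rho$, which preserves \eqref{small}. The same remark takes care of smaller balls. So it is enough to verify \eqref{hyp} for $\mu$, for every $k$, with $\beta=1/2$ and $K=K(k,s)$.

Let $\ell$ be large in terms of $k$. Choose $\psi\in C_c^\infty(-\frac18,\frac18)$ of integral one, with vanishing moments of orders $1,\dots,\ell-1$. Put $\epsilon_i=2^i/N$, and let $i_0$ be the last index with $\epsilon_{i_0}\le N^{-1/2}$. Then
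$$\phi_{\epsilon_0}=\phi_{\epsilon_0}*\psi_{\epsilon_{i_0}}+(\phi-\phi*\psi)_{\epsilon_0}
+\sum_{i=1}^{i_0}\phi_{\epsilon_0}*(\psi_{\epsilon_{i-1}}-\psi_{\epsilon_i}).$$
Every term is of the form considered in Lemma \ref{shell}. The first has $\eta<2$, and the others have $\ell$ vanishing moments. Thus $A_t=T_t^\varphi+R_t$, where
$$\|\varphi\|_{m,1}\le C_m,\qquad\|R_1\|\le CN^{2-\ell/8},\qquad\|\nabla^2R_1\|\le CN^3 .$$
The last bound comes from Proposition \ref{gauss} with $\eta\le\sqrt N$. That proposition also bounds $\nabla T_1^\varphi$ and $(t\partial_t)^jT_t^\varphi$ independently of $N$.

The kernel of $R_1$ is a multiple of $\rho^{1-N}g(\rho-1)$, where $g$ is supported in $[-\frac14,\frac14]$ and $\|g^{(i)}\|_1\le CN^i$. The operator $t\partial_t$ acts on kernels as $-(Dy\cdot\partial+Q)$, and $Q\le sN$. Estimating $L^1$ norms of kernels, we find $\|(t\partial_t)^{2j}R_t\|\le CN^{2j}$. By the Landau--Kolmogorov inequality in the variable $\log t$,
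$$\|(t\partial_t)^jR_t\|^2\le CN^{2j}\|R_1\|,\qquad j\le k .$$
Integration by parts gives $\|\nabla R_1\|^2\le\sqrt N\,\|R_1\|\,\|\nabla^2R_1\|$. For $\ell$ large, both right hand sides are bounded independently of $N$.

This proves the first condition in \eqref{hyp}, and also $\|\nabla A_1\|\le C$. Finally, $\mu$ has covariance at most $4I$, so for $t\le1$
$$\|(I-A_t)g\|_2^2\le\int\|X_{\delta_ty}g\|_2^2\,d\mu(y)\le4t^2\|\nabla g\|_2^2 .$$
Taking $g=A_1f$ gives the second condition. Proposition \ref{crit} completes the proof.
\end{proof}

\section{Groups of step two}
\begin{proof}[Proof of Theorem \ref{two}(i)]
Choose $k\ge3$ with $k/(k-1)<p$, and suppose first that $d\ge k$. Integrating in the central variable and then in polar coordinates on $V_1$, we get $M_Bf\le\mathcal S_G(M_2f)$. Here $M_2$ is the Euclidean maximal operator along $V_2$, whose norm is at most $C_p$ by \cite{SS}. Proposition \ref{rot} applies with $H$ the free step two group of rank $k$, and $\mathcal S_H$ is bounded on $L^p$ by \cite{RS}.

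If $d<k$, then $Q\le k^2$. Polar coordinates give a probability measure $\sigma$ on $G$ such that
$$M_Bf(g)\le Q\int\sup_{t>0}\frac1t\int_0^t|f(g\cdot(rx+r^2z))|\,dr\,d\sigma(x,z).$$
Since $[x,z]=0$, the inner operator is transferred from the maximal operator along the parabola in $\R^2$. The latter is bounded on $L^p$ for all $p>1$ \cite{SW}, and Proposition \ref{transfer} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}(ii)]
We show that the $X_0$ coordinate of a random point of $B$ concentrates at two nonzero values. Use coordinates $(b,x,w)\in\R\times\R^n\times\R^n$ in which $X_0=\partial_b$ and $X_j=\partial_{x_j}+b\,\partial_{w_j}$. Then $B$ consists of the points
$$\Big(a(1),\int_0^1v,\int_0^1av\Big),\qquad a(0)=0,\quad\int_0^1(\dot a^2+|v|^2)\le1.$$
Fix $a$, with mean $\bar a$, variance $\sigma^2$ and energy $e=\int\dot a^2$. The attainable points $(x,w)$ form the image of the unit ball of $\R^{2n}$ under $T\otimes I_n$, where
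$$T=\sqrt{1-e}\begin{pmatrix}1&0\\ \bar a&\sigma\end{pmatrix}.$$
This ellipsoid has volume $\omega_{2n}(\det T)^n$, where $\omega_{2n}$ is the volume of the unit ball.

Expand $a(\tau)=\bar a+\sqrt2\sum_{k\ge1}\alpha_k\cos k\pi\tau$, and put $e'=\pi^2\sum_{k\ge2}k^2\alpha_k^2$. Then $\pi^2\sigma^2\le e-\frac34e'$. Since $\frac4{27}-e(1-e)^2=(e-\frac13)^2(\frac43-e)$, we obtain
$$(\det T)^2\le\Lambda-c\big((e-\tfrac13)^2+e'\big),\qquad\Lambda=\frac4{27\pi^2}.$$
On the other hand $b=a(1)=-2\sqrt2\sum_{k\text{ odd}}\alpha_k$, so $|b|=\frac{\sqrt8}\pi\sqrt{e-e'}+O(\sqrt{e'})$. With $b_*=\sqrt{8/3}/\pi$, it follows that
$$(\det T)^2\le\Lambda-c(|b|-b_*)^2 .$$

For fixed $b$, choose a $1/n$-net of size $O(n^3)$ among the attainable matrices $T$. If $\|T-T'\|\le1/n$, then $TT^T\le T'T'^T+(C/n)I$. The slice of $B$ at $b$ therefore has volume at most
$$Cn^3\omega_{2n}\Lambda^{n/2}\exp\big(-cn(|b|-b_*)^2\big).$$
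The paths $a=\frac b2(1-\cos\pi\tau)$ with $|b-b_*|\le cn^{-1/2}$ show that $|B|\ge cn^{-1/2}\omega_{2n}\Lambda^{n/2}$. By symmetry in $b$, at least a quarter of $B$ satisfies $|b-b_*|\le\epsilon$, where $\epsilon=C\sqrt{\log n/n}$.

Now transfer $M_B$ to the action of $G$ on $\R$ by translation by $b$. The maximal function of $1_{[-2\epsilon,2\epsilon]}$ is at least $1/4$ at the points $-tb_*$, $1\le t\le2$. Hence $\|M_B\|_{p\to p}\ge c\epsilon^{-1/p}$.
\end{proof}

\section{Spherical means in higher step}
The fields $X_0=\partial_{x_0}+|x|^2\partial_u$ and $X_j=\partial_{x_j}$ generate a measure preserving right action of $\mathcal E_n$ on $\R\times\R^n\times\R$. The element $(a,y)\in V_1$ acts by
\begin{equation}\label{act}
(x_0,x,u)\mapsto\Big(x_0+a,\ x+y,\ u+a\Big(\frac{|x|^2+|x+y|^2}2-\frac{|y|^2}6\Big)\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{three}(i)]
\emph{Necessity.} On $\R^3$ let
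\begin{equation}\label{h}
h(\zeta)=|\zeta|^{-2}\big(\log(1/|\zeta|)\big)^{-1}1_{\{|\zeta|<1/2\}},
\end{equation}
and put $f=h(x_0,|x|^2-1,u)$. Then $f\in L^p$ for $p\le3/2$.

Take $(x_0,|x|,u)$ near $(-1,1,-5/6)$, and define
$$r^2=3(|x|^2+1)-6u/x_0,\qquad t^2=x_0^2+r^2.$$
Then $r$ is near $1$. On the sphere $a^2+|y|^2=t^2$, the equations $a=-x_0$ and $|x+y|=1$ define a nonempty subsphere of codimension two. By \eqref{act}, the argument of $h$ vanishes on this subsphere, so the integral of $f$ over the sphere diverges. This happens on an open set of points $(x_0,x,u)$, and Proposition \ref{transfer} shows that $\mathcal S_{\mathcal E_n}$ is unbounded.

\emph{Sufficiency.} Every six dimensional subspace of $V_1$ has an orthonormal basis $X_0',\dots,X_5'$ in which $X_1',\dots,X_5'$ are orthogonal to $X_0$. These vectors satisfy the relations of $\mathcal E_5$. By Proposition \ref{rot} we may therefore assume $n=5$. We verify \eqref{hyp} with $k=1$ for the spherical means $A_t$.

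Take the Fourier transform along the abelian ideal spanned by $X_0,Y_j,Z$, and complete the square. This decomposes the right regular representation into representations on $L^2(\R^5)$ in which
$$X_j=\partial_{x_j},\qquad X_0=i(\nu+\lambda|x|^2),\qquad\nu\in\R,\ \lambda\ne0.$$
Let $U_a$ be multiplication by $e^{ia\lambda|x|^2/2}$, and let $\Sigma_r$ be the Euclidean spherical mean of radius $r$. As in \eqref{act},
$$A_t=ct^{-4}\int_{-t}^tr^3e^{ia(\nu-\lambda r^2/6)}\,U_a\Sigma_rU_a\,da,\qquad r=\sqrt{t^2-a^2}.$$
On $\R^5$ the multiplier of $\Sigma_r$ is $O(\min(1,(r|\xi|)^{-2}))$, and that of $r\partial_r\Sigma_r$ is bounded.

Differentiate at $t=1$. All terms are uniformly bounded, except possibly the one in which the derivative falls on the phase. The bilinear form of that term is at most
$$C|\lambda|\int_\R\big\||\xi|^{-1}\widehat{U_af}\big\|_2\,\big\||\xi|^{-1}\widehat{U_{-a}g}\big\|_2\,da .$$
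In the variable $\xi$, $U_a$ is the free Schr\"odinger group at time $-a\lambda/2$. The smoothing estimate of Kato and Yajima \cite{KY},
$$\int_\R\big\||\xi|^{-1}e^{i\tau\Delta_\xi}\phi\big\|_2^2\,d\tau\le C\|\phi\|_2^2,$$
holds in dimensions at least three. It bounds the form by $C\|f\|_2\|g\|_2$. Thus $\|t\partial_tA_t\|\le C$.

For the second condition we use a theorem of Ricci and Stein \cite[Section 2]{RiS}. If a product of compact connected analytic submanifolds of $G$ has nonempty interior, then the convolution of smooth densities on them is a function satisfying an $L^1$ H\"older condition.

The sphere $S\subset V_1$ is symmetric, and it generates $G$ because it generates $G/[G,G]$. By Baire's theorem, some product set $S^{2^m}$ has interior. Hence $\|(I-A_t)A_1^{2^m}\|\le Ct^\epsilon$ for some $\epsilon>0$. Iterating
$$\|(I-A_t)A_1^j\|^2\le2\|(I-A_t)A_1^{2j}\|$$
gives the second condition in \eqref{hyp}. Proposition \ref{crit} now applies for $p>3/2$.
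\end{proof}

\begin{proof}[Proof of Theorem \ref{three}(ii)]
Let $m=s-2$ and $\kappa(z)=z^m(1-z)$. The fields $\partial_{x_0}+\kappa''(x_0)|x|^2\partial_u$ and $\partial_{x_j}$, $1\le j<d$, generate a Lie algebra of step at most $s$. They therefore define a measure preserving action of the free nilpotent group.

Suppose that $(a,y)\in V_1$ moves $(x_0,x,u)$ to $(x_0',x',u')$. Put $v=y/a$, and use the coordinate $\tilde u=u-\kappa'(x_0)|x|^2$. Two integrations by parts along the segment give
$$\tilde u'=\tilde u+2\kappa(x_0)\,x\cdot v-2\kappa(x_0')\,x'\cdot v+2|v|^2\int_{x_0}^{x_0'}\kappa .$$
Let $c_0=2\int_0^1\kappa$. Start from a point with
$$|x_0|\le\epsilon^{1/m},\qquad|x|\le1,\qquad\tilde u=-c_0\lambda,\quad1\le\lambda\le2,$$
and choose $t=(1-x_0)\sqrt{1+\lambda}$.

On the sphere of radius $t$, the band $|a-(1-x_0)|\le\epsilon$ has measure comparable to $\epsilon$. On this band $|v|^2=\lambda+O(\epsilon)$, and so
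$$|x_0'-1|\le\epsilon,\qquad|x'|\le C,\qquad|\tilde u'|\le C\epsilon.$$
These inequalities define a set of measure $O(\epsilon^2)$. The maximal function of its indicator is at least $c\epsilon$ on a set of measure $c\epsilon^{1/m}$. By Proposition \ref{transfer}, boundedness forces $\epsilon^{p+1/m}\le C\epsilon^2$ as $\epsilon\to0$, that is, $p\ge2-1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}(iii)]
Let the basis $X_j,Y_j,Z$ be orthogonal, with $|X_j|=1$ and $|Y_j|=|Z|=R$. Suppose that the maximal operators of the unit balls were bounded on $L^p$ uniformly in $n$ and $R$.

Transfer them to the action \eqref{act} and let $R\to\infty$. By Fatou's lemma and a dilation, the same bound holds for the law of $(a,y)\in V_1$, the first $n+1$ coordinates of a uniform point in the ball of radius $\sqrt{2n+2}$ in $\R^{2n+2}$.

Apply this bound to continuous compactly supported functions of
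$$x_0,\qquad\rho=(|x|^2-n^2)/n,\qquad v=(u-n^2x_0)/n .$$
In these variables Lebesgue measure is proportional to $(1+\rho/n)^{n/2-1}dx_0\,d\rho\,dv$. As $n\to\infty$, $|y|^2/n\to1$ in probability, and $(a,x\cdot y/n)$ converges in law to a pair of independent standard Gaussians $(g_0,g_1)$. By Fatou's lemma again, the operator
$$f\mapsto\sup_{t>0}\E\Big|f\Big(x_0+tg_0,\ \rho',\ v+tg_0\Big(\frac{\rho+\rho'}2-\frac{t^2}6\Big)\Big)\Big|,\qquad\rho'=\rho+2tg_1+t^2,$$
would be bounded on $L^p(e^{\rho/2}dx_0\,d\rho\,dv)$.

On the open set where $3\rho-6v/x_0>0$, take $t^2=3\rho-6v/x_0$. The surface parametrised by $(g_0,g_1)$ then passes through the origin, so the expectation of the function \eqref{h} is infinite. Approximating that function from below, we obtain a contradiction for $p\le3/2$.
\end{proof}

\end{document}
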